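\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\renewcommand{\P}{\mathbf{P}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cl}[1]{\langle #1\rangle}

\title[Sharp constants for prescribed components]{Sharp constants for real algebraic hypersurfaces with many prescribed components}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $D$ be a very ample divisor on a smooth real projective variety of dimension $n$ with a real point. Ancona proved that any closed hypersurface $\Sigma$ of $\R^n$ occurs at least $cm^n$ times in the real locus of some member of $|mD|$, for an unspecified $c>0$. We find the best constant when $\Sigma$ is the two-dimensional torus: it is $D^3/6$, on every threefold. More generally, the largest number of tori in a real complete intersection surface is asymptotic to its geometric genus. In every dimension we obtain explicit constants for all products of spheres. They are attained simultaneously, and none can be raised without lowering another. As an application, the least degree of a smooth real surface in $\P^3$ whose real locus consists of $\nu$ tori is asymptotic to $(6\nu)^{1/3}$.
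\end{abstract}
\maketitle

\section{Introduction}
We study how many times a given manifold can occur among the components of a real algebraic hypersurface. Throughout, $X$ is a smooth, geometrically connected projective variety over $\R$, of dimension $n\geq2$ and with $X(\R)\neq\emptyset$, and $D$ is a real very ample divisor on $X$. Members of $|mD|$ are always real. We write $b(\cdot)$ for the sum of the Betti numbers modulo $2$, and $T^e$ for the torus of dimension $e$. Unless otherwise stated, the constants in $O(\cdot)$ depend only on $X$ and $D$.

\subsection{The number of prescribed components}
For $1\leq r\leq n-1$, a \emph{complete intersection of degree $m$ and codimension $r$} will mean the intersection $Z$ of $r$ members of $|mD|$ which meet transversally in $X(\C)$. The Smith--Thom inequality and \cite[Proposition 2.2]{AnconaCI} give
\begin{equation}\label{smith}
b(Z(\R))\leq b(Z(\C))=\binom{n-1}{r-1}D^nm^n+O(m^{n-1}).
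\end{equation}

\begin{defn}
Let $\Sigma$ be a nonempty closed manifold of dimension $n-r$, possibly disconnected. For a closed manifold $S$, let $\cN_\Sigma(S)$ be the largest $\nu$ such that some union of components of $S$ is diffeomorphic to $\nu$ disjoint copies of $\Sigma$. Let $\cM_\Sigma(m)$ be the maximum of $\cN_\Sigma(Z(\R))$ over the complete intersections $Z$ of degree $m$ and codimension $r$.
\end{defn}

By a probabilistic argument, Ancona \cite{Ancona} proved that $\cM_\Sigma(m)\geq cm^n$ for some $c>0$ and all large $m$, provided that $\Sigma$ embeds in $\R^n$ with trivial normal bundle. The exponent is optimal by \eqref{smith}, and the remaining problem is to find the best constant. For circles in a surface it is $D^2/2$, by \cite[Theorem 5]{G}. We have not found in the literature any connected $\Sigma$ of dimension at least two for which it is determined, even when $X=\P^3$. Our first result settles the case of the torus.

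\begin{thm}\label{thm threefold}
If $n=3$, then
\[
\cM_{T^2}(m)=\frac{D^3}{6}\,m^3+O(m^2\log^2m).
\]
More generally, if $\Sigma$ is the disjoint union of $k\geq1$ tori and of at most $k$ spheres, then $\cM_\Sigma(m)=\frac{D^3}{6k}m^3+O(m^2\log^2m)$.
\end{thm}

Thus the constant depends on $X$ only through $D^3$. The upper bound is stronger than the bound $D^3/4$ given by \eqref{smith}, and comes from a classical argument of Arnold \cite{Arnold}. The new part is the construction. For comparison, the boundary of a thin tube around a maximal complete intersection curve in $\P^3$ has only about $m^3/8$ tori.

\subsection{Hypersurfaces with many products of spheres}
The construction works in every dimension. We encode the product $S^{j_1}\times\dots\times S^{j_p}$, where all $j_i\geq1$, by the monomial $s_{j_1}\cdots s_{j_p}$ in variables $s_1,s_2,\dots$. Distinct monomials give manifolds with distinct Poincar\'e polynomials. Let $\Phi(t)=\sum_{p\geq1}\phi_pt^p$ be the series with coefficients in $\Q[s_1,s_2,\dots]$ determined by $\phi_1=1$ and
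\begin{equation}\label{functional}
\Phi(2t)=2\Phi(t)+\sum_{j\geq1}s_j\Phi(t)^{j+1}.
\end{equation}
If $[t^p]$ denotes the coefficient of $t^p$, this means that
\begin{equation}\label{recursion phi}
(2^p-2)\phi_p=\sum_{j=1}^{p-1}s_j\,[t^p]\Phi(t)^{j+1}\qquad(p\geq2).
\end{equation}
The first values are
\[
\phi_2=\frac{s_1}{2},\qquad \phi_3=\frac{s_1^2+s_2}{6},\qquad
\phi_4=\frac{7s_1^3+22s_1s_2+12s_3}{168}.
\]
For a product of spheres $\Sigma$ of dimension $n-1$, let $c_\Sigma$ be the coefficient of its monomial in $\phi_n$. It is positive, by \eqref{recursion phi} and induction.

\begin{thm}\label{thm products}
There are smooth hypersurfaces $Z_m\in|mD|$ such that, for all products of spheres $\Sigma$ of dimension $n-1$ simultaneously,
\[
\cN_\Sigma(Z_m(\R))=c_\Sigma D^nm^n+O(m^{n-1}\log^2m).
\]
The other components of $Z_m(\R)$ have total Betti number $O(m^{n-1}\log^2m)$. Moreover, $c_{T^{n-1}}=1/n!$ and $\sum_\Sigma c_\Sigma\, b(\Sigma)=1$.
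\end{thm}

By \eqref{smith} and the last identity, no sequence of hypersurfaces can improve one of these constants without losing on another. This gives a sharp constant in each dimension: if $\Sigma$ is a disjoint union of products of spheres with multiplicities proportional to the coefficients of $\phi_n$, then $\cM_\Sigma(m)\sim D^nm^n/b(\Sigma)$.

\subsection{Real loci consisting of tori}
One can also prescribe the whole real locus without losing on the constant.

\begin{thm}\label{thm exact}
For every $\theta<1$ there is $m_0$ with the following property. For every even $m\geq m_0$ and every integer $\nu$ with $0\leq\nu\leq\theta D^nm^n/n!$, some smooth $Z\in|mD|$ has real locus diffeomorphic to the disjoint union of $\nu$ copies of $T^{n-1}$.
\end{thm}

Together with Theorem \ref{thm threefold}, this shows that the least degree of a smooth real surface in $\P^3$ whose real locus consists of $\nu$ tori is $(1+o(1))(6\nu)^{1/3}$.

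\subsection{Complete intersections}
Theorems \ref{thm threefold} and \ref{thm products} will follow from the next two statements. For a product of spheres $\Sigma$ of dimension $n-r$, let $c_{\Sigma,r}$ be the coefficient of its monomial in $[t^n]\Phi(t)^r$.

\begin{thm}\label{thm ci}
Let $1\leq r\leq n-1$. There are complete intersections $Z_m$ of degree $m$ and codimension $r$ such that, for all products of spheres $\Sigma$ of dimension $n-r$,
\[
\cN_\Sigma(Z_m(\R))=c_{\Sigma,r}D^nm^n+O(m^{n-1}\log^2m).
\]
The other components have total Betti number $O(m^{n-1}\log^2m)$. Moreover,
\begin{equation}\label{two identities}
c_{T^{n-r},r}=[t^n](e^t-1)^r\qquad\text{and}\qquad
\sum_\Sigma c_{\Sigma,r}\,b(\Sigma)=\binom{n-1}{r-1}.
\end{equation}
\end{thm}

\begin{thm}\label{thm surfaces}
Let $n\geq3$ and $r=n-2$. Then
\[
\cM_{T^2}(m)=\frac{r(3r+1)}{24}\,D^nm^n+O(m^{n-1}\log^2m).
\]
The main term is that of the geometric genus of a complete intersection surface of degree $m$. The same formula gives the largest number of orientable components of positive genus.
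\end{thm}

We do not determine the best constant for $S^2$, for surfaces of higher genus, or for tori of dimension at least three; see Section \ref{section comments}.

\subsection{Organization of the paper}
Section \ref{section main} deduces Theorems \ref{thm ci} and \ref{thm surfaces}, and then Theorems \ref{thm threefold} and \ref{thm products}, from a construction stated as Proposition \ref{construction}. That construction is carried out in Section \ref{section construction}, and adapted in Section \ref{section exact} to prove Theorem \ref{thm exact}. Section \ref{section comments} contains open questions and a comparison with earlier work.

\section{Counting components and proof of the main results}\label{section main}

\subsection{The counting polynomials}
If $L$ is a finite disjoint union of products of spheres, we write $\cl L$ for the sum of the monomials of its components. A point has monomial $1$. We put $s_0=2$, so that $\cl{L\times S^j}=s_j\cl L$ for all $j\geq0$.

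For $k\geq1$ let $\lambda(k)=\lfloor\log_2k\rfloor+1$ and $k^*=k-(n-1)\lambda(k)$. Define polynomials $E_k$ in a variable $x$ by $E_k=0$ for $k\leq0$, $E_1=x$, and, for $k\geq1$,
\begin{equation}\label{recursion E}
E_{2k}=2E_k+\sum_{j=1}^{n-1}s_jE_kE_{k^*}^{\,j},\qquad E_{2k+1}=E_{2k}+x.
\end{equation}

\begin{prop}\label{construction}
There is an integer $a\geq1$, depending only on $X$ and $D$, with the following property. Let $1\leq r\leq n-1$, $k\geq1$ and $m\geq2ak$. Then there are a complete intersection $Z$ of degree $m$ and codimension $r$, and a union $L$ of components of $Z(\R)$, all products of spheres, such that
\[
\cl L=(2a)^nD^n\,[x^n]E_k^{\,r}.
\]
\end{prop}

The proof occupies Section \ref{section construction}. To use the proposition, we compare $E_k(x)$ with $\Phi(kx)$. Estimates for polynomials in the $s_j$ are meant coefficient by coefficient.

\begin{lemma}\label{asymptotics}
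Let $e_p(k)=[x^p]E_k$. For $1\leq p\leq n$ and $k\geq2$,
\[
e_p(k)=\phi_pk^p+O(k^{p-1}\log^2k).
\]
\end{lemma}
\begin{proof}
The $E_k$ have no constant term, and \eqref{recursion E} gives $e_1(k)=k$. We argue by induction on $p\geq2$. Let $k$ be large and put $h=\lfloor k/2\rfloor$. Both $h$ and $h^*$ are $k/2+O(\log k)$, and
\[
e_p(k)=2e_p(h)+\sum_{j=1}^{p-1}s_j\,[x^p]E_hE_{h^*}^{\,j}.
\]
The sum involves only the coefficients $e_i$ with $i<p$. By induction and \eqref{recursion phi}, it equals $(2^p-2)\phi_p(k/2)^p$ up to an error $O(k^{p-1}\log^2k)$. For $p=2$ the sum is $s_1hh^*$, and the error is only $O(k\log k)$. Hence $\Delta(k)=e_p(k)-\phi_pk^p$ satisfies
\[
\Delta(k)=2\Delta(\lfloor k/2\rfloor)+
\begin{cases}O(k\log k)&\text{if }p=2,\\ O(k^{p-1}\log^2k)&\text{if }p\geq3.\end{cases}
\]
Now iterate. For $p=2$ we get $O(\log k)$ terms of size $O(k\log k)$. For $p\geq3$ the terms are bounded by a geometric series of ratio $2^{2-p}$.
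\end{proof}

\begin{proof}[Proof of Theorems \ref{thm ci} and \ref{thm products}]
Set $s_1=1$ and $s_j=0$ for $j\geq2$. The solution of \eqref{functional} is then $e^t-1$, which gives the first identity in \eqref{two identities}. If instead we set every $s_j=2$, the monomial of $\Sigma$ becomes $b(\Sigma)$ and the solution is $t/(1-t)$. This gives the second identity.

Apply Proposition \ref{construction} with $k=\lfloor m/2a\rfloor$. By Lemma \ref{asymptotics},
\[
\cl L=D^nm^n\,[t^n]\Phi(t)^r+O(m^{n-1}\log^2m).
\]
In particular $b(L)=\binom{n-1}{r-1}D^nm^n+O(m^{n-1}\log^2m)$. By \eqref{smith}, the rest of $Z(\R)$ has total Betti number $O(m^{n-1}\log^2m)$. This proves Theorem \ref{thm ci}, and Theorem \ref{thm products} is the case $r=1$.
\end{proof}

\subsection{The upper bound for surfaces}
The next lemma is a form of Arnold's inequality \cite{Arnold}; see \cite{DK} for its extensions by Kharlamov and others. We include the proof, since our surfaces need not be simply connected.

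\begin{lemma}\label{arnold}
Let $Z$ be a smooth, geometrically connected real projective surface of geometric genus $p_g$, and let $\beta=\dim H_1(Z(\C);\Z/2)$. The number $\nu$ of orientable components of positive genus of $Z(\R)$ is at most $p_g+1+2\beta$.
\end{lemma}
\begin{proof}
Write $Y=Z(\C)$ and $F=Z(\R)$, and let $\overline Y$ be the quotient of $Y$ by complex conjugation. Orient the $\nu$ components, and let $U\subset H^2(Y;\R)$ be the span of their Poincar\'e duals.

We first show that $\dim U\leq p_g$. The components are disjoint, and the self-intersection of each is minus its Euler characteristic. So the intersection form is nonnegative on $U$. The class $\omega$ of a real ample divisor is anti-invariant under conjugation. We have a decomposition
\[
H^2(Y;\R)=P\oplus\R\omega\oplus P',
\]
preserved by conjugation, where $P$ is the real part of $H^{2,0}\oplus H^{0,2}$ and $P'$ is the space of real primitive $(1,1)$-classes. The invariant part $P^+$ of $P$ consists of the real parts of the holomorphic forms defined over $\R$, and has dimension $p_g$. Since conjugation fixes $U$ pointwise, $U\subset P^+\oplus P'$. The form is negative definite on $P'$, so $U\cap P'=0$. Hence $\dim U\leq p_g$.

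To bound $\dim U$ from below, we use the Smith exact sequence with coefficients in $\Z/2$ (see \cite[Chapter III]{Bredon}):
\[
\cdots\to H_{i+1}(\overline Y,F)\to H_i(\overline Y,F)\oplus H_i(F)\to H_i(Y)\to H_i(\overline Y,F)\to\cdots.
\]
For $i=4$ it gives $\dim H_4(\overline Y,F)\leq1$. For $i=3$ it then gives $\dim H_3(\overline Y,F)\leq1+\beta$, by Poincar\'e duality. For $i=2$ it shows that the map $H_2(F)\to H_2(Y)$ induced by inclusion has a kernel of dimension at most $1+\beta$.

The torsion subgroup of $H_2(Y;\Z)$ is isomorphic to that of $H_1(Y;\Z)$, so its reduction modulo $2$ has dimension at most $\beta$. Therefore at least $\nu-1-2\beta$ of the components are independent modulo $2$ in the lattice $H_2(Y;\Z)/\mathrm{torsion}$. They are then independent over $\R$, and $\dim U\geq\nu-1-2\beta$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm surfaces} and \ref{thm threefold}]
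Let $Z$ be a complete intersection surface of degree $m$. By the Lefschetz theorem, $Z(\C)$ is connected and has the same first homology as $X(\C)$. So $\beta=O(1)$ and $p_g=\chi(\mathcal O_Z)+O(1)$. By the Koszul resolution and the Riemann--Roch theorem,
\[
\chi(\mathcal O_Z)=\int_X(1-e^{-mD})^r\,\mathrm{td}(X)=D^nm^n\,[t^n](1-e^{-t})^r+O(m^{n-1}).
\]
Since $n=r+2$,
\[
[t^n](1-e^{-t})^r=[t^n](e^t-1)^r=\frac r6+\frac14\binom r2=\frac{r(3r+1)}{24}.
\]
The upper bound of Lemma \ref{arnold} therefore matches the number of tori in Theorem \ref{thm ci}. This proves Theorem \ref{thm surfaces}. Theorem \ref{thm threefold} follows by taking $r=1$, because $\phi_3=(s_1^2+s_2)/6$ provides asymptotically as many spheres as tori.
\end{proof}

\section{Proof of Proposition \ref{construction}}\label{section construction}
Here is the idea. Let $f$ and $h$ have about the same degree, let $\sigma$ have much smaller degree, and consider
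\[
F=f^2-\eps^2\sigma\,(h^2-\eps^2).
\]
Where $\sigma>0$ and $h\neq0$, the zero set of $F$ consists of two copies of $\{f=0\}$. Where $\sigma<0$, it is the product of $\{f=h=0\}$ with a circle. If $\sigma$ separates the tori of $\{f=0\}$ from those of $\{f=h=0\}$, both families contribute. This mirrors the identity $e^{2t}-1=2(e^t-1)+(e^t-1)^2$, which governs the geometric genus. To iterate, we work with many functions at once, each accompanied by its own separating function $\sigma$.

\subsection{Totally real intersections}
Embed $X$ in $\P^N$ by $|D|$, and let $q$ be the sum of the squares of the homogeneous coordinates. Let $\cP_k$ be the space of functions $P/q^k$ on $X(\R)$, where $P$ is a real form of degree $2k$. These spaces contain the constants, increase with $k$, and satisfy $\cP_k\cP_l\subset\cP_{k+l}$. The functions of $\cP_1$ embed $X(\R)$ in a Euclidean space, so $\bigcup_k\cP_k$ is dense in $C^1(X(\R))$. A common zero of several functions is \emph{regular} if their differentials are independent there.

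The following lemma rests on the known existence of totally real divisors of large degree on a real curve (compare \cite{Scheiderer}). We give a direct proof.

\begin{lemma}\label{totally real}
There are $a\geq1$ and $u_1,\dots,u_n\in\cP_a$ with at least $\delta:=(2a)^nD^n$ regular common zeros in $X(\R)$.
\end{lemma}
\begin{proof}
Choose $v_1,\dots,v_{n-1}\in\cP_1$ with a regular common zero, and perturb them generically. By Bertini's theorem, the corresponding quadrics cut out transversally a smooth connected curve $C\subset X$ with $C(\R)\neq\emptyset$. Let $g$ be its genus and $J$ its Jacobian. The bundle $H=\mathcal O_C(2)$ has degree $d=2^nD^n$. For $k\geq1$ consider
\[
\alpha_k:C(\R)^{kd}\to J(\R),\qquad (p_i)\mapsto\textstyle\sum_ip_i-kH.
\]
This map is a submersion at every tuple with more than $2g$ distinct entries, since no nonzero holomorphic differential vanishes at all of them.

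Fix $k$ with $kd>2g$. Torsion points are dense in the compact abelian Lie group $J(\R)$, so some tuple with distinct entries has torsion image. Let $l$ be a large multiple of its order, and put $a=kl$. Repeating each entry $l$ times gives a point of $\alpha_a^{-1}(0)$ at which $\alpha_a$ is a submersion.

If two entries $p_i,p_j$ of this point are equal, the vector which moves them in opposite directions is tangent to the fibre. So the condition $p_i=p_j$ locally defines a hypersurface of the fibre. Hence the fibre contains a tuple with distinct entries. For $l$ large, every section of $aH$ is the restriction of a form of degree $2a$. As our divisor is real, it is cut out by a real form.

We obtain $u_n\in\cP_a$ such that $v_1,\dots,v_{n-1},u_n$ have $ad$ regular common zeros. For $i<n$ put $u_i=\prod_{j=1}^a(v_i-j\eta)$. If $\eta>0$ is small, then $u_1,\dots,u_n$ have at least $a^{n-1}\cdot ad=\delta$ regular common zeros.
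\end{proof}

We fix this value of $a$, and say that a function has \emph{weight at most $k$} if it belongs to $\cP_{ak}$.

\begin{lemma}\label{many}
Let $A$ be a finite set. There are functions $y_\alpha$, $\alpha\in A$, of weight at most $1$, with the following property. For every subset $I\subset A$ of size $n$, the $y_\alpha$ with $\alpha\in I$ have $\delta$ regular common zeros at which $|y_\beta|>1$ for all $\beta\notin I$.
\end{lemma}
\begin{proof}
Take linear combinations of $u_1,\dots,u_n$ of which any $n$ are independent. Any $n$ of them have $\delta$ regular common zeros, and this persists if we add small constants. For generic constants, no $n+1$ of the functions have a common zero, since a smooth image of $X(\R)$ in $\R^{n+1}$ has measure zero. Finally, multiply all the functions by a large constant.
\end{proof}

\subsection{Systems of functions}\label{subsec systems}
Fix a finite set $A$ and functions $y_\alpha$ as in Lemma \ref{many}. We call the zeros provided by that lemma the \emph{centres}. Around them we fix small, pairwise disjoint closed \emph{balls} in $X(\R)$, all avoiding some real hyperplane. On a ball whose centre is associated with $I$, we require $|y_\alpha|<1$ for $\alpha\in I$ and $|y_\beta|>1$ for $\beta\notin I$. Let $W$ be any open neighbourhood of the set of centres which is contained in the union of the balls.

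\begin{defn}
A \emph{system} is a finite family of triples $(f_i,\sigma_i,Q_i)_{i\in R}$, where $f_i,\sigma_i\in\bigcup_k\cP_k$ and $Q_i\in\Z[s_1,s_2,\dots][x]$, together with a union of balls $V_I$, possibly empty, for each nonempty $I\subset R$. The following conditions are required.
\begin{enumerate}
\item[(S1)] If $i\in I$, then $\sigma_i<0$ on $V_I$.
\item[(S2)] If $i\notin I$, then $\sigma_i>0$ on $V_I$ and $f_i$ has no zero on $V_I$.
\item[(S3)] The common zeros in $V_I$ of the $f_i$, $i\in I$, are regular and lie in $W$. The closed manifold $L_I$ which they form is a disjoint union of products of spheres, and
\[
\cl{L_I}=\delta\,[x^n]\prod_{i\in I}Q_i.
\]
\end{enumerate}
\end{defn}

By (S1) and (S2), the sets $V_I$ are pairwise disjoint.

For each $k\geq1$ we have an \emph{initial system}, indexed by $A$:
\begin{equation}\label{initial}
f_\alpha=\prod_{j=1}^k(y_\alpha-j\eta),\qquad\sigma_\alpha=y_\alpha^2-1,\qquad Q_\alpha=kx,
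\end{equation}
where $\eta>0$ is small. If $|I|=n$, we let $V_I$ be the union of the $\delta$ balls associated with $I$; we choose the balls small enough that the $y_\alpha$, $\alpha\in I$, are coordinates on each of them. Then $L_I$ consists of $\delta k^n$ points. For all other $I$ we take $V_I=\emptyset$.

\subsection{Two operations on systems}
Each operation replaces some triples of a system by a single triple, whose index we denote by $*$. In the proofs, $I$ denotes a set of untouched indices. The sets $V_I$ with $I\neq\emptyset$ are kept, so only the sets $V_{I\cup\{*\}}$ have to be defined.

\begin{lemma}\label{product}
Replacing two triples $(f_0,\sigma_0,Q_0)$ and $(f_1,\sigma_1,Q_1)$ of a system by $(f_0f_1,\sigma_0\sigma_1,Q_0+Q_1)$ gives a system.
\end{lemma}
\begin{proof}
Put $V_{I\cup\{*\}}=V_{I\cup\{0\}}\cup V_{I\cup\{1\}}$. Conditions (S1) and (S2) are immediate. The function $f_1$ has no zero on the first of these two sets, and $f_0$ has none on the second. So $L_{I\cup\{*\}}=L_{I\cup\{0\}}\sqcup L_{I\cup\{1\}}$, and these zeros are regular.
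\end{proof}

The second operation relies on the following computation.

\begin{lemma}\label{tube}
Let $V$ be a union of balls. Let $G$ be a finite, possibly empty, family of smooth functions, and let $f_0,\dots,f_j$ be further smooth functions. Assume that the common zeros of all these functions in $V$ are regular and form a set $L\subset W$. Put
\[
F_\eps=\sum_{i=0}^j\eps^{2i}b_if_i^2-\eps^{2j+2}\rho_\eps,
\]
where the $b_i$ are smooth and positive on $V$, the function $(p,\eps)\mapsto\rho_\eps(p)$ is smooth on $V\times[0,1]$, and $\rho_0>0$ on $L$. Then, for small $\eps>0$, the common zeros of $G$ and $F_\eps$ in $V$ are regular, lie in $W$, and form a manifold diffeomorphic to $L\times S^j$.
\end{lemma}
\begin{proof}
Put $z_i=f_i/\eps^{j+1-i}$, so that
\[
\eps^{-2j-2}F_\eps=\sum_{i=0}^jb_iz_i^2-\rho_\eps.
\]
Since $V$ is compact, there is a constant $K$ such that $|z|<K$ at every zero of $F_\eps$ in $V$. In particular, the common zeros of $G$ and $F_\eps$ in $V$ approach $L$ as $\eps\to0$.

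Near $L$ the set $\{G=0\}$ is a manifold. A neighbourhood of $L$ in it is diffeomorphic to the product of $L$ with a ball of $\R^{j+1}$, in such a way that $(f_0,\dots,f_j)$ is the second projection. Use the variables $(l,z)$, where $l\in L$. On every compact subset of $L\times\R^{j+1}$, the function $\eps^{-2j-2}F_\eps$ converges smoothly to
\[
\sum_{i=0}^jb_i(l)z_i^2-\rho_0(l).
\]
The zero set of this limit is regular and diffeomorphic to $L\times S^j$. Enlarge $K$ so that it lies in $\{|z|<K\}$. The lemma now follows from the stability of compact regular zero sets under $C^1$-small perturbations.
\end{proof}

\begin{lemma}\label{quadric}
Let $(f_i,\sigma_i,Q_i)$, $0\leq i\leq p$, be triples of a system, with $p\geq0$. With the convention $f_{p+1}=\sigma_{p+1}=1$, put
\[
F=\sum_{i=0}^{p+1}(-\eps^2)^i\,\sigma_1\cdots\sigma_i\,f_i^2,\qquad
Q=\sum_{j=0}^ps_j\,Q_0Q_1\cdots Q_j.
\]
For small $\eps>0$, replacing these $p+1$ triples by $(F,\sigma_0,Q)$ gives a system.
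\end{lemma}
\begin{proof}
Put $V_{I\cup\{*\}}=\bigcup_{j=0}^pV_{I\cup\{0,\dots,j\}}$. The sign conditions in (S1) and (S2) are inherited from the old system. As $\eps\to0$, the function $F$ tends uniformly to $f_0^2$, which is positive on $V_I$. This completes the verification of (S2).

Let $b_i=(-1)^i\sigma_1\cdots\sigma_i$. On $V_{I\cup\{0,\dots,j\}}$ the functions $\sigma_1,\dots,\sigma_j$ are negative, $\sigma_{j+1}$ is positive, and $f_{j+1}$ has no zero. So $b_0,\dots,b_j$ are positive there, and so is $-b_{j+1}f_{j+1}^2$. Lemma \ref{tube} applies with $G=(f_i)_{i\in I}$ and
\[
\rho_\eps=-\sum_{i=j+1}^{p+1}\eps^{2(i-j-1)}b_if_i^2.
\]
There are finitely many pairs $(I,j)$, so one value of $\eps$ works for all of them. The new zeros are regular and lie in $W$, and
\[
L_{I\cup\{*\}}\cong\bigsqcup_{j=0}^pL_{I\cup\{0,\dots,j\}}\times S^j.
\]
This gives $\cl{L_{I\cup\{*\}}}=\delta\,[x^n]\,Q\prod_{i\in I}Q_i$, as (S3) requires.
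\end{proof}

Note that this operation leaves the separating function $\sigma_0$ unchanged. This is why the separating functions keep a small weight.

\subsection{End of the proof}
Let $w(k)$ be the number of ones in the binary expansion of $k$. Thus $w(2k)=w(k)$, $w(2k+1)=w(2k)+1$, and $w(l)\leq\lambda(k)$ for $1\leq l\leq k$. Say that a triple $(f,\sigma,Q)$ has \emph{type $k$} if $f$ has weight at most $k$, $\sigma$ has weight at most $2w(k)$, and $Q=E_k$. For $k\geq1$ we have three rules.
\begin{itemize}
\item Lemma \ref{product} turns triples of types $2k$ and $1$ into one of type $2k+1$.
\item If $k^*\leq0$, Lemma \ref{quadric} with $p=0$ turns a triple of type $k$ into one of type $2k$.
\item If $k^*\geq1$, apply Lemma \ref{quadric} with $p=n-1$ to a triple of type $k$ followed by $n-1$ triples of type $k^*$. The weight of $F$ is at most
\[
\max\{2k,\ 2k^*+2(n-1)\lambda(k)\}=2k,
\]
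and $Q=E_{2k}$ by \eqref{recursion E}. So the new triple has type $2k$.
\end{itemize}
By induction on $k$, there is therefore a number $t(k)$ such that any $t(k)$ triples of type $1$ in any system can be replaced by one triple of type $k$, the other triples being unchanged.

Take $|A|=r\,t(k)$, and start from the initial system \eqref{initial} with one factor in each $f_\alpha$. Its triples have type $1$. We arrive at a system of $r$ triples $(f_i,\sigma_i,E_k)$ of type $k$. The manifold $L=L_{\{1,\dots,r\}}$ is a union of components of $\{f_1=\dots=f_r=0\}$. It consists of regular zeros, and $\cl L=\delta\,[x^n]E_k^{\,r}$.

Write $f_i=P_i/q^{ak}$, and let $\ell$ be a real linear form with no zero on the balls. The forms $\ell^{m-2ak}P_i$ have degree $m$ and still cut out $L$ regularly in a neighbourhood of $L$. After a small generic real perturbation they meet transversally in $X(\C)$, by Bertini's theorem, and $L$ persists up to isotopy. This proves Proposition \ref{construction}.\qed

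\section{Proof of Theorem \ref{thm exact}}\label{section exact}
We modify the last step of the construction so that no zero survives outside the balls. We may assume $\theta>0$. Choose $J$ so large that $2^J\geq n$ and
\begin{equation}\label{choice of J}
\theta\,2^{Jn}<n!\binom{2^J}{n}.
\end{equation}
Put $c=\delta\binom{2^J}{n}$. Take $|A|=2^J$, and fix the functions $y_\alpha$ and the balls. In this section, constants may also depend on these choices.

\begin{lemma}\label{clean}
There is a constant $K$ with the following property. For every $k\geq1$ and every sufficiently small neighbourhood $W$ of the centres, there is a function of weight at most $2^Jk+K$ whose whole zero set in $X(\R)$ is regular, lies in $W$, and consists of $ck^n$ tori $T^{n-1}$.
\end{lemma}
\begin{proof}
Start from the initial system \eqref{initial}. Group its triples in pairs, and apply Lemma \ref{quadric} with $p=1$ to each pair. Repeat until, after $J-1$ rounds, two triples $(f_0,\sigma_0,Q)$ and $(f_1,\sigma_1,Q)$ remain.

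Each separating function has weight at most $2$. So a round changes a bound $v$ on the weights of the $f_i$ into $2v+2$, and $f_0,f_1$ have weight at most $2^{J-1}(k+2)$. Only the variable $s_1$ occurs in $Q$, so all the $L_I$ are unions of tori. At $s_1=1$ a round changes $Q$ into $2Q+Q^2$, and we end with $Q=(1+kx)^{2^{J-1}}-1$.

The disjoint sets $V=V_{\{0\}}$ and $V'=V_{\{0,1\}}$ do not depend on $k$ or $W$. By density, we can fix $\tau,\tau'\in\bigcup_l\cP_l$ such that $\tau$ is negative at the centres in $V$ and positive outside the interior of $V$, and $\tau'$ has the same properties with respect to $V'$. Assume that $W$ is so small that $\tau<0$ on $W\cap V$ and $\tau'<0$ on $W\cap V'$. Put
\[
F=f_0^2+\eps^2\tau f_1^2+\eps^4\tau'.
\]
This function has weight at most $2^Jk+K$, for some $K$ independent of $k$ and $W$. It is positive outside $V\cup V'$.

On $V$, apply Lemma \ref{tube} with $j=0$ and $\rho_\eps=-\tau f_1^2-\eps^2\tau'$. On $V'$, apply it with $j=1$, $b_1=\tau$ and $\rho_\eps=-\tau'$. For small $\eps$, the zero set of $F$ is regular, lies in $W$, and is diffeomorphic to $(L_{\{0\}}\times S^0)\sqcup(L_{\{0,1\}}\times S^1)$. The number of its tori is
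\[
\delta\,[x^n](2Q+Q^2)=\delta\,[x^n](1+kx)^{2^J}=ck^n.\qedhere
\]
\end{proof}

Now let $0\leq\nu\leq\theta D^nm^n/n!$, and put $k_0=\lfloor(\nu/c)^{1/n}\rfloor$. By \eqref{choice of J} and the equality $\delta=(2a)^nD^n$, we have
\begin{equation}\label{room}
2a\cdot2^Jk_0\leq\theta'm
\end{equation}
for a constant $\theta'<1$. Write $\nu=ck_0^n+c\mu+j$ with $0\leq j<c$. Then $\mu=O(m^{n-1})$. Expanding $\mu$ in base $2^n$, we can write $\mu=k_1^n+\dots+k_p^n$, where the $k_i$ are powers of $2$ and each power occurs fewer than $2^n$ times. In particular $k_1+\dots+k_p=O(m^{1-1/n})$.

The torus $T^{n-1}$ embeds in $\R^n$. So some smooth function on $X(\R)$ has a regular zero set consisting of $j$ tori. By density, the same is true of a function of weight $O(1)$.

Multiply this function successively by the functions of Lemma \ref{clean} for $k=k_0,\dots,k_p$, omitting $k_0$ if it is zero. Before each multiplication, add a small constant so that the current function vanishes at no centre, and choose $W$ disjoint from its zero set. The final product has a regular zero set consisting of exactly $\nu$ tori, and its weight is at most $2^Jk_0+O(m^{1-1/n})$.

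By \eqref{room}, this product belongs to $\cP_{m/2}$ for all large even $m$. A small generic real perturbation of its numerator defines the required smooth member of $|mD|$.\qed

\section{Further comments and related results}\label{section comments}

\subsection{Some questions}
Fix $e\geq1$ and let $n=r+e$. The coefficients of $(\exp(t)-1)/t$ are at least those of $1+t/2$. So Theorem \ref{thm ci} and \eqref{smith} give
\[
2^{-e}\binom re\leq\liminf_{m\to\infty}\frac{\cM_{T^e}(m)}{D^nm^n}
\leq\limsup_{m\to\infty}\frac{\cM_{T^e}(m)}{D^nm^n}\leq2^{-e}\binom{r+e-1}{e}.
\]
For tori of any dimension, our constant is therefore optimal up to a factor which tends to $1$ as the codimension grows. Is it exactly optimal for $e\geq3$? For hypersurfaces, this asks whether $\cM_{T^{n-1}}(m)\sim D^nm^n/n!$. The proof of Lemma \ref{arnold} is special to surfaces.

For a surface $\Sigma$ of genus $g\geq2$ in a threefold, Lemma \ref{arnold} and \eqref{smith} bound the best constant by $D^3\min\{1/6,1/(2g+2)\}$. Is this bound attained for $g=2$ or $g=3$? The case of $S^2$ is close to Harnack's problem for surfaces. In $\P^3$, the largest number of components of all topological types is known to lie asymptotically between $\frac38m^3$ and $\frac5{12}m^3$; see \cite{Bihan,Brugalle}.

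\subsection{Arbitrary components}
Lemma \ref{totally real} also gives Ancona's theorem for every $\Sigma$, with a constant proportional to $D^n$. Suppose that $\Sigma$ is diffeomorphic to a union of compact components, consisting of regular zeros, of $\{P_1=\dots=P_r=0\}\subset\R^n$, where $\deg P_i\leq d$. By Seifert's theorem \cite{Seifert}, this holds for some $d$ whenever $\Sigma$ embeds in $\R^n$ with trivial normal bundle.

For small $\eta>0$, the functions $v_i=\prod_{j=1}^k(u_i-j\eta)$ have $\delta k^n$ regular common zeros. For large $K$, the map $(Kv_1,\dots,Kv_n)$ sends a small neighbourhood of each of them diffeomorphically onto a ball containing $\Sigma$. Composing with the $P_i$ and taking $k=\lfloor m/2ad\rfloor$, we get
\[
\liminf_{m\to\infty}\frac{\cM_\Sigma(m)}{m^n}\geq\frac{D^n}{d^n}.
\]
For the quartic torus in $\R^3$ this gives only $D^3/64$.

\subsection{Earlier constructions}
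Perturbing a doubled hypersurface is a classical device. It goes back at least to Wiman \cite{Wiman}, and Orevkov \cite{Orevkov} iterated it for plane curves. The closest construction to ours is that of Bihan \cite{Bihan}, who combined doubling with patchworking to obtain recursive bounds for the Betti numbers of projective hypersurfaces. Further bounds of this kind are due to Arnal \cite{Arnal}. Hypersurfaces which asymptotically attain \eqref{smith} were obtained by patchworking in projective spaces by Itenberg and Viro \cite{IV}, and in toric varieties by Bertrand \cite{Bertrand}. These higher-dimensional results concern Betti numbers. What we add to doubling is the simultaneous control of all partial intersections of a family of hypersurfaces, by separating functions of small degree. This lets us follow the diffeomorphism type of almost every component, on an arbitrary $X$.

Finally, Mikhalkin \cite{Mikhalkin} showed that a smooth complex projective hypersurface of geometric genus $p_g$ contains $p_g$ disjoint Lagrangian tori which are independent in homology. His tori are not required to be real components. Theorem \ref{thm products} shows that, to leading order, the same number of tori can be found among the components of one real locus.

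\end{document}
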